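\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{xspace}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}

\newcommand{\CONGEST}{\ensuremath{\mathsf{CONGEST}}\xspace}
\newcommand{\NC}{\ensuremath{\mathsf{NC}}\xspace}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\ID}{\operatorname{ID}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\Paths}{\textsc{Paths}\xspace}
\newcommand{\Count}{\textsc{Count}\xspace}
\newcommand{\Requests}{\textsc{Requests}\xspace}

\title{The Provable Complexity of Distributed Triangle Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
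\maketitle

\begin{abstract}
We determine, up to polylogarithmic factors, the largest lower bounds for triangle problems in the \CONGEST model that can be proved without new circuit lower bounds. Let $n$ be the number of vertices and $\Delta$ the maximum degree.
\begin{itemize}
\item Triangle Enumeration requires $\tilde\Omega(\min\{\sqrt{\Delta},n^{1/3}\})$ rounds. The previous bound was $\tilde\Omega(\Delta^{1/3})$. Hence the known $\tilde O(n^{1/3})$-round algorithm is nearly optimal for every $\Delta\ge n^{2/3}$.
\item This bound is tight in the supported model, where a supergraph of the input is known in advance. The same algorithm multiplies $d$-sparse matrices in $\tilde O(d^{3/2})$ rounds of the supported low-bandwidth model, improving on $O(d^{1.867})$ for semirings and $O(d^{1.832})$ for fields.
\item A lower bound of $\sqrt\Delta\cdot(\log n)^{\omega(1)}$ for Enumeration, or of $(\log n)^{\omega(1)}$ for Detection, Counting, or expander routing, would show that an explicit function in \NC has no circuits of near-linear size and polylogarithmic depth. For Detection, a barrier of this kind was known only at $n^{\Omega(1/\log\log n)}$ rounds.
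\end{itemize}
The last result rests on an unconditional reduction, with polylogarithmic overhead, from distributed expander routing to centralized parallel routing. The network builds a sequence of hypercubes of doubling size, and each hypercube computes the embedding of the next. The true complexity of Detection remains open.
\end{abstract}

\section{Introduction}\label{se:intro}

Triangles can be found in a network using only information from one hop away, so the whole difficulty of finding them lies in the limited bandwidth. The upper and lower bounds for this task are far apart, except for listing triangles in the densest graphs. This paper closes part of the gap and shows that raising the lower bounds much further requires a breakthrough in circuit complexity.

\paragraph{The \CONGEST Model.}
The network is a graph $G=(V,E)$ whose vertices have distinct $O(\log n)$-bit identifiers and know $n=|V|$ and an upper bound $\Delta\ge2$ on the degrees. In one synchronous round, a vertex may send a \emph{word} of $\Theta(\log n)$ bits along each of its edges. Local computation and private random bits are free. We write w.h.p.\ for probability $1-1/\poly(n)$.

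\paragraph{The Supported Model.}
In the \emph{supported} \CONGEST model~\cite{SS13}, all vertices know a graph $H$ of maximum degree at most $\Delta$, and they communicate along the edges of $H$. The input is a subgraph $G\subseteq H$, and each vertex is told which of its own edges are in $G$. Every \CONGEST algorithm runs in this model, so lower bounds for it carry over to \CONGEST.

\paragraph{Distributed Triangle Problems.}
We consider three problems.
\begin{description}
\item[Detection.] Some vertex answers ``yes'' if and only if $G$ has a triangle.
\item[Counting.] The vertices output numbers that add up to the number of triangles.
\item[Enumeration.] The vertices output lists whose union is the set of triangles.
\end{description}
Izumi and Le Gall~\cite{IL17} gave the first sublinear algorithms. Chang, Pettie, and Zhang~\cite{CPZ19} solved all three problems in $\tilde O(n^{1/2})$ rounds by decomposing the network into expanders, and Chang and Saranurak~\cite{CS19,CPSZ21} lowered this to $\tilde O(n^{1/3})$. Exchanging neighborhoods takes $O(\Delta)$ rounds. Enumeration needs $\Omega(n^{1/3}/\log n)$ rounds on graphs with $\Theta(n^2)$ edges~\cite{IL17,PRS18}, which gives $\Omega(\Delta^{1/3}/\log n)$ in general. For Detection, the best published lower bound is $\Omega(\log\log n)$, due to Assadi and Sundaresan~\cite{AS25}.

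Chang, Pettie, and Zhang asked whether the $n^{1/3}$ lower bound persists at smaller degrees, and in which regimes the bound $\min\{\Delta,n^{1/3}\}$ can be beaten.

\paragraph{Expander Routing.}
A lazy random walk stays put with probability $1/2$ and otherwise moves to a random neighbor. Its stationary distribution is $\pi(v)=\deg(v)/2|E|$. The \emph{mixing time} is the least $t$ such that, from every start, the walk is at each $v$ after $t$ steps with probability $(1\pm 1/|V|)\pi(v)$. In the \emph{routing problem}, each vertex $v$ is the source and the destination of at most $\deg(v)$ words, which are addressed by identifier. Ghaffari, Kuhn, and Su~\cite{GKS17} and Ghaffari and Li~\cite{GL18} solve it in $\tau\cdot2^{O(\sqrt{\log n})}$ rounds on graphs of mixing time $\tau$. Whether a polylogarithmic overhead is possible is open; see~\cite{HP26} for a recent account.

\paragraph{Circuit Barriers.}
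Eden, Fiat, Fischer, Kuhn, and Oshman~\cite{EFFKO22} showed that an $n^{\Omega(1)}$ lower bound for Detection would imply new circuit lower bounds. Assadi and Sundaresan~\cite{AS25} lowered this threshold to $n^{\Omega(1/\log\log n)}$. The argument simulates a circuit inside each expander and pays the routing overhead to do so. They observed that the threshold would drop to $\polylog(n)$ \emph{if} polylogarithmic routing were discovered. We obtain that threshold without the assumption.

\paragraph{Our Results.}
We prove that Enumeration needs $\tilde\Omega(\min\{\sqrt\Delta,n^{1/3}\})$ rounds, even in the supported model (Theorem~\ref{th:lower}). We match this bound in the supported model (Theorem~\ref{th:supported}). We then exhibit a function $f\in\NC$ for which at least one of the following holds (Theorem~\ref{th:general} and Corollary~\ref{cor:barrier}).
\begin{enumerate}
\item The function $f$ has no circuits of size $N\polylog(N)$ and depth $\polylog(N)$ on $N$-bit inputs.
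\item In \CONGEST, Detection and Counting take $\polylog(n)$ rounds, routing takes $\poly(\tau,\log n)$ rounds, and the complexity of Enumeration is $\tilde\Theta(\min\{\sqrt\Delta,n^{1/3}\})$.
\end{enumerate}
Proving the first statement would be a breakthrough. To our knowledge, no superlinear size bound is known for any explicit function, even at logarithmic depth~\cite{Val77}. Thus the $n^{1/3}$ lower bound does extend down to $\Delta=n^{2/3}$, and it cannot be extended to polynomially smaller degrees without such a breakthrough.

These results fall short of settling the three problems. We give no faster unconditional algorithm for them in plain \CONGEST and no better lower bound for Detection. We also expect the first statement to be true, so the second should be read as a limit on proofs.

\subsection{Technical Overview}

All circuits are Boolean, with fan-in two. Their size counts inputs, gates, and outputs. A function is in \NC if it has logspace-uniform circuits of polynomial size and polylogarithmic depth.

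\begin{definition}\label{def:overhead}
Let $f$ be a length-preserving function on binary strings. Its \emph{overhead} $\sigma_f(N)$ is the least integer $\sigma$ such that, for every $N'\le N$, some circuit of size at most $\sigma N'$ and depth at most $\sigma$ computes $f$ on $N'$-bit inputs.
\end{definition}

Since local computation is free, all vertices can find the same optimal circuit by exhaustive search. The difficulty is that evaluating a circuit needs routing, and computing the routes is itself the task for which we want the circuit.

\paragraph{Breaking the Cycle.}
Known routing algorithms embed each level of a hierarchy into the level before it, so their losses multiply. We use the previous level only as a computer. For any $k$, a spanning tree and random walks embed a random graph on $k$ terminals \emph{directly} into $G$, with a quality that does not depend on $k$. This graph has a description of $\tilde O(k)$ bits. A hypercube on $k/2$ terminals can therefore load it and evaluate a circuit that embeds a $k$-vertex hypercube into it. The old hypercube is then discarded, and its congestion has no effect on the new one.

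\paragraph{Where $\sqrt\Delta$ Comes From.}
In a random graph with $\Delta^{3/2}$ vertices and degree $\Delta$, an edge lies in about $\sqrt\Delta$ triangles. Yet any $\Delta^{3/2}$ edges span only $\tilde O(1)$ triangles per edge. So a vertex must learn about one new edge for every triangle it lists, which takes about $\sqrt\Delta$ rounds.

Conversely, color the vertices with about $\sqrt\Delta$ colors. In about $\sqrt\Delta$ rounds, a vertex $j$ can learn all edges between its neighborhood and its own color class. If $j$ is then told about one edge $e$ in its neighborhood, it lists \emph{every} triangle on $e$ whose third vertex has $j$'s color. Each edge thus needs to reach only one common neighbor per color. Processing the edges in decreasing order of their number of triangles keeps the congestion low.

\subsection{Additional Related Works}

Simulating circuits in a network goes back to Drucker, Kuhn, and Oshman~\cite{DKO14}. Embedding a random graph by random walks is the first step of~\cite{GKS17}, and~\cite{GL18} simulates parallel algorithms once routing is available. Our paths pass through a random midpoint, as in Valiant and Brebner~\cite{VB81} and Broder, Frieze, and Upfal~\cite{BFU94}. The passage from expanders to general graphs is that of~\cite{CPZ19}.

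Our lower bound follows the plan of~\cite{IL17,PRS18}, with a sharper count of the triangles spanned by few edges of a sparse random graph. The use of color classes descends from~\cite{DLP12,IL17}, and the order in which we process edges is a coarse form of the truss decomposition~\cite{Coh08}. Gupta et al.~\cite{GHKSS22,GKSSV25} first showed that a known bounded-degree graph with many triangles can be processed faster than trivially, by extracting dense clusters. For a survey of distributed subgraph finding, see~\cite{CH22}.

\subsection{Organization}

Section~\ref{se:routing} reduces distributed routing to a circuit that finds paths in an expander. Section~\ref{se:paths} shows that such paths can be found in \NC. Section~\ref{se:triangle} contains the results on triangles, and Section~\ref{se:conclusion} lists open problems.

Logarithms are binary and $[k]=\{0,\dots,k-1\}$. We use the following Chernoff bounds for a sum $X$ of independent $[0,1]$-valued variables. If $\Exp X\le\mu$, then $\Pr[X\ge2\mu]\le e^{-\mu/3}$, and $\Pr[X\ge x]\le2^{-x}$ for all $x\ge6\mu$. If $\Exp X\ge\mu$, then $\Pr[X\le\mu/2]\le e^{-\mu/8}$.

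\section{Algorithm for Expander Routing}\label{se:routing}

In this section $G$ is a connected graph with $m\ge1$ edges and at most $n$ vertices, and the vertices know an upper bound $\tau$ on its mixing time. A lazy walk of $\tau$ steps ends at $v$ with probability between $\deg(v)/4m$ and $3\deg(v)/4m$, wherever it starts. In particular, the diameter is at most $\tau$. Let $q=\lceil C\log n\rceil$ for a large constant $C$.

\paragraph{Slots and Processors.}
Let $M=2^h$ satisfy $2m\le M<4m$. Build a BFS tree and list the vertices in preorder. If the vertices before $v$ have total degree $x$, then $v$ \emph{owns} the integers in
\[
\bigl[\,xM/2m,\ (x+\deg(v))M/2m\,\bigr).
\]
We call the elements of $[M]$ \emph{slots}. Each vertex $v$ owns between $\deg(v)$ and $2\deg(v)$ slots, and each subtree owns an interval of slots. In $O(\tau)$ rounds every vertex learns $m$, its own slots, and the intervals of its children's subtrees. A packet addressed to a slot can then follow the tree path to its owner.

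For $0\le\ell\le h$, cut $[M]$ into $2^\ell$ equal intervals, the \emph{level-$\ell$ blocks}, numbered by $[2^\ell]$. Each block has a \emph{processor}, which is simulated by the owner of its first slot. We regard $[2^\ell]$ as the vertex set of the $\ell$-dimensional hypercube.

\begin{definition}
A \emph{level-$\ell$ router of cost $Q$} is information, stored at the vertices, that lets every level-$\ell$ processor send a word to each of its hypercube neighbors within $Q$ rounds.
\end{definition}

\paragraph{Specification of the Black Box.}
Let $k=2^\ell$. A \emph{link table} is a map $T:[k]\times[q]\to[k]$. The pair $(a,s)$ is a \emph{link} between $a$ and $T(a,s)$. The links that are not loops form an undirected multigraph $R_T$ on $[k]$. The table is \emph{good} if $R_T$ has maximum degree at most $7q$ and its Laplacian has second smallest eigenvalue at least $q/4$.

A \emph{path circuit} of order $k$ and quality $\rho$ reads a link table and random bits, and has the following properties.
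\begin{description}
\item[(P1)] Its size is at most $\rho k$ and its depth is at most $\rho$.
\item[(P2)] Its output consists of $k$ fields of equal length. Field $a$ holds one sequence of at most $\rho$ links for each hypercube neighbor $a'$ of $a$.
\item[(P3)] On every good table, with probability at least $1-n^{-3}$, each such sequence is a walk from $a$ to $a'$ in $R_T$, and no link occurs more than $\rho$ times in the whole output.
\end{description}
So a path circuit is a centralized parallel algorithm that embeds a hypercube into a given expander.

\begin{theorem}\label{th:routing}
Suppose that path circuits of quality $\rho$ exist for the orders $2,4,\dots,M$. Then $\poly(\rho,\tau,\log n)$ rounds of preprocessing allow the following, w.h.p.
\begin{itemize}
\item[(a)] Consider a circuit known to all vertices, of depth $\delta$ and size at most $wM\le\poly(n)$, with at most $w$ inputs and outputs attached to each slot. It can be evaluated in $w\delta\cdot\poly(\rho,\tau,\log n)$ rounds.
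\item[(b)] Any instance of the routing problem can be solved in $\poly(\rho,\tau,\log n)$ rounds.
\end{itemize}
\end{theorem}

The theorem follows from two lemmas. The point of the first is that the new cost $Q_0$ does not depend on the old cost $Q$.

\begin{lemma}[Doubling]\label{le:doubling}
There is a $Q_0=\poly(\rho,\tau,\log n)$ with the following property. For any $1\le\ell\le h$, given a level-$(\ell-1)$ router of cost $Q\ge1$, we can build a level-$\ell$ router of cost $Q_0$ in $Q\cdot\poly(\rho,\tau,\log n)$ rounds, with failure probability $O(n^{-3})$.
\end{lemma}

\begin{lemma}[Evaluation]\label{le:evaluate}
Suppose we have a level-$\ell$ router of cost $Q\ge1$. Consider a circuit known to all vertices, of depth $\delta$ and size at most $w2^\ell\le\poly(n)$, with at most $w$ inputs and outputs attached to each level-$\ell$ processor. It can be evaluated in $O(Qw\delta\log^2n)$ rounds.
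\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:routing}]
Level $0$ has a single processor and needs no router. Applying Lemma~\ref{le:doubling} $h=O(\log n)$ times gives a level-$h$ router of cost $Q_0$, in a total of $hQ_0\cdot\poly(\rho,\tau,\log n)$ rounds. The level-$h$ processors are the slots, so (a) follows from Lemma~\ref{le:evaluate}.

For (b), place at most one outgoing message in each slot. The $r$th slot of a vertex $v$ also creates a \emph{mailbox}, which has key $(\ID(v),r)$ and remembers its slot number. Sort the messages by destination. Using a segmented prefix count, give the $r$th message for $v$ the key $(\ID(v),r)$. Now sort messages and mailboxes together by key, so that each message is next to its mailbox, and copy it in. Finally, sort the mailboxes by slot number. With Batcher's sorting network~\cite{Bat68} this is a circuit of size $M\polylog(n)$ and depth $\polylog(n)$, and (a) applies.
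\end{proof}

\subsection{Subroutines}

A family of walks has \emph{congestion} $c$ if no edge is traversed more than $c$ times in total. If the walks also have length at most $\Lambda$, then one word can be sent along each of them in $O(c\Lambda)$ rounds, by advancing all packets one hop at a time.

\begin{proof}[Proof of Lemma~\ref{le:evaluate}]
Replace large fan-outs by binary trees. The size grows by a constant factor and the depth becomes $O(\delta\log n)$. Distribute the gates evenly among the processors and evaluate the circuit layer by layer. The wires entering one layer form a bipartite multigraph of degree $O(w)$ between sending and receiving processors. By K\H{o}nig's theorem it splits into $O(w)$ partial permutations. A permutation known in advance can be routed on the hypercube in $O(\ell)$ steps, using the Bene\v{s} network~\cite{Lei92}. Each step takes $Q$ rounds.
\end{proof}

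\begin{lemma}[Blocks]\label{le:blocks}
Fix a level, and choose at most $w$ pairs of slots inside each block. The tree paths between the owners of these pairs have length at most $2\tau$ and congestion at most $2w$.
\end{lemma}
\begin{proof}
Let $I$ be the interval of slots owned by the subtree below a given tree edge. A path uses this edge only if exactly one slot of its pair lies in $I$. At most two blocks meet both $I$ and its complement.
\end{proof}

\begin{lemma}[Random Links]\label{le:links}
Let $k=2^\ell$ with $1\le\ell\le h$. In $\poly(\tau,\log n)$ rounds, and with failure probability at most $n^{-3}$, we can construct a good link table $T$ whose row $a$ is known to processor $a$. Each link is realized by a stored walk in $G$ between its two processors. These walks have length $O(\tau)$ and congestion $O(q\tau)$.
\end{lemma}
\begin{proof}
Each link $(a,s)$ is created independently, by a token that starts at processor $a$ and travels in three legs.
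\begin{enumerate}
\item It follows the tree to the owner of a uniformly random slot of block $a$.
\item It takes $\tau$ steps of the lazy random walk.
\item It picks a uniformly random slot of the vertex it has reached. It follows the tree to the processor of the block $b$ containing that slot.
\end{enumerate}
We set $T(a,s)=b$. The vertices record the route of the token, so it can be retraced in either direction.

Every slot is picked in the third leg with probability between $1/8m$ and $3/4m$. Hence for all $b$,
\begin{equation}\label{eq:target}
\frac1{4k}\le\Pr[T(a,s)=b]\le\frac3k .
\end{equation}
Except with probability $ke^{-q}$, every block receives at most $6q$ tokens. Then $R_T$ has maximum degree at most $7q$, and by Lemma~\ref{le:blocks} the first and third legs have congestion $O(q)$.

When the second leg begins, the expected number of tokens at $v$ is at most $2\deg(v)\cdot qk/M\le2q\deg(v)$. A lazy step preserves this bound. So in each step, the expected number of tokens crossing a given edge is at most $2q$. It reaches $12q$ with probability at most $2^{-12q}$. A union bound over edges and steps gives the congestion and the running time. (We may assume $\tau\le\poly(n)$, as every connected graph mixes in polynomial time.)

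The Laplacian $\mathcal L$ of $R_T$ is a sum of independent matrices $(\mathbf e_a-\mathbf e_b)(\mathbf e_a-\mathbf e_b)^{\mathsf T}$, one per link. Each is positive semidefinite and has norm at most $2$. With $J$ the all-ones matrix, \eqref{eq:target} gives
\[
\Exp\mathcal L\;\succeq\;\frac q{4k}\sum_{a,b}(\mathbf e_a-\mathbf e_b)(\mathbf e_a-\mathbf e_b)^{\mathsf T}\;=\;\frac q2\Bigl(I-\frac Jk\Bigr).
\]
The matrix Chernoff bound~\cite{Tro12} concerns a sum of independent positive semidefinite matrices of dimension at most $k$, each of norm at most $\beta$. It says that if the expectation has least eigenvalue at least $\mu$, then the sum has least eigenvalue at least $\mu/2$, except with probability $ke^{-\mu/8\beta}$. Apply it on the orthogonal complement of the all-ones vector, with $\mu=q/2$ and $\beta=2$. The eigenvalue condition fails with probability at most $ke^{-q/32}$.
\end{proof}

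\subsection{Proof of Lemma~\ref{le:doubling}}

\paragraph{Algorithm.}
Let $k=2^\ell$.
\begin{enumerate}
\item Construct a link table $T$ at level $\ell$ by Lemma~\ref{le:links}.
\item Each level-$\ell$ processor sends its row of $T$, along the tree, to the level-$(\ell-1)$ processor whose block contains it.
\item The level-$(\ell-1)$ processors evaluate the path circuit of order $k$, supplying its random bits themselves.
\item Field $a$ of the output is returned along the tree to level-$\ell$ processor $a$.
\end{enumerate}

\paragraph{Analysis.}
By (P1), a row or a field has at most $\rho$ bits. Hence Steps 2 and 4 take $O(\rho\tau)$ rounds by Lemma~\ref{le:blocks}. Step 3 takes $O(Q\rho^2\log^2n)$ rounds by Lemma~\ref{le:evaluate}. With probability $1-O(n^{-3})$ the table is good and (P3) holds.

The new router consists of the output fields and the stored walks of the links. To reach a hypercube neighbor, processor $a$ attaches the corresponding sequence of links to its message, making a packet of $O(\rho)$ words. All packets then advance one link at a time, in $\rho$ stages. In a stage each link carries at most $\rho$ packets, so the stage takes $O(\rho^2\cdot q\tau\cdot\tau)$ rounds. The cost is $Q_0=O(\rho^3q\tau^2)$, and the old router plays no part in it. \qed

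\section{Algorithm for Finding Short Paths}\label{se:paths}

We now describe the explicit function $f$. Its input consists of a header followed by records of equal length. The header names one of three tasks, \Paths, \Count, or \Requests, together with its parameters. The output has the same layout, and records are padded to leave room for it. Malformed inputs are mapped to zeros. This section defines \Paths, and Section~\ref{se:general} defines the other two tasks. We write
\[
\sigma=\sigma_f(n^3).
\]
For large $n$, every input that we form has at most $n^3$ bits.

\begin{lemma}\label{le:paths}
The task \Paths is in \NC. It yields path circuits of quality $\sigma\cdot\polylog(n)$ for all orders $k=2^\ell$ with $2\le k\le2n^2$.
\end{lemma}

\paragraph{Terminology.}
Let $r$ be the power of two with $14q\le r<28q$. Give each vertex of $R_T$ exactly $r$ \emph{ports}: one for each incident link, in order of the links' names, and the rest meaning ``stay''. A sequence of port numbers determines a walk from any start. Choosing ports uniformly gives the transition matrix $W=I-\mathcal L/r$, which is symmetric and doubly stochastic.

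If $T$ is good, the eigenvalues of $\mathcal L$ are at most $14q$. So all eigenvalues of $W$ except the top one lie in $[0,1-1/112]$. For $L=\lceil112\ln(2k)\rceil$ we get
\begin{equation}\label{eq:mix}
\frac1{2k}\le W^L(a,b)\le\frac3{2k}\qquad\text{for all }a,b.
\end{equation}

\paragraph{Algorithm.}
Record $a$ of the input contains row $a$ of $T$. For each hypercube neighbor $a'>a$, it also contains two integers $U,U'\in[r^L]$. For each such pair $a<a'$, do the following.
\begin{enumerate}
\item Read $U$ as a sequence of $L$ ports. Follow it from $a$, and let $b$ be the endpoint.
\item Let $Z=r^LW^L(a',b)$ be the number of sequences of $L$ ports that lead from $a'$ to $b$. Select the one of lexicographic rank $U'\bmod Z$.
\item Join the two half-walks at $b$. Output the links of the resulting walk in field $a$, and in reverse order in field $a'$.
\end{enumerate}
If some degree exceeds $r$, or some $Z$ is zero, output zeros.

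\begin{proof}[Proof of Lemma~\ref{le:paths}]
The powers $(rW)^t$ for $t\le L=O(\log k)$ are obtained by $L$ products of integer matrices. The sequence in Step 2 is found one port at a time. If $t$ steps remain, the number of completions that begin with a port leading to $u$ is $(rW)^{t-1}(u,b)$. So the next port is determined by prefix sums and comparisons. All pairs $a,a'$ are handled in parallel, and the task is in \NC.

The input has $k\polylog(n)$ bits. Fixing the header in an optimal circuit for $f$, and treating all $U,U'$ as random bits, gives (P1) and (P2). To verify (P3), let $T$ be good.

The first half-walk is a uniform port sequence. Given its endpoint $b$, each sequence from $a'$ to $b$ is selected with probability at most $\lceil r^L/Z\rceil/r^L\le2/Z$. By~\eqref{eq:mix}, any given port sequence from $a'$, ending at $b$ say, is therefore selected with probability at most
\[
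W^L(a,b)\cdot\frac2{r^LW^L(a',b)}\le\frac6{r^L}.
\]
Thus a half-walk starting at $c$ uses a given port of $u$ in step $t$ with probability at most $6W^{t-1}(c,u)/r$. Each vertex starts exactly $\ell$ half-walks, the matrix $W$ is doubly stochastic, and a link has two ports. So the expected number of half-walks that use a given link in step $t$ is at most $12\ell/r\le1$.

Different hypercube edges are independent, and each contributes at most $2$ to this number. Hence the number reaches $2q$ with probability at most $2^{-q}$. Take a union bound over the $kq$ links and $L$ steps. Except with probability $n^{-3}$, every link occurs at most $4qL$ times in the output.
\end{proof}

\section{Triangle Enumeration}\label{se:triangle}

\subsection{A Lower Bound for Every Degree}

\begin{theorem}\label{th:lower}
Any algorithm that solves Enumeration with probability at least $2/3$ on all $n$-vertex graphs of maximum degree at most $\Delta$ needs
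\[
\Omega\left(\frac1{\log n}\cdot\min\left\{\frac{\sqrt\Delta}{\log^{1/4}\Delta},\ n^{1/3}\right\}\right)
\]
rounds, even in the supported model.
\end{theorem}

Let $\nu$ be large and $\nu^{-1/2}\le p\le1$. With probability $1-o(1)$, the random graph $\mathcal G(\nu,p)$ has the following properties.
\begin{description}
\item[(H1)] Its maximum degree is at most $2\nu p$.
\item[(H2)] It has at least $(\nu p)^3/12$ triangles.
\item[(H3)] Every set of $x$ vertices spans at most $3px^2+3x\log\nu$ edges.
\end{description}
The first two are standard. For (H3), a fixed set spans at most $px^2/2$ edges in expectation. It violates the bound with probability at most $\nu^{-3x}$, and there are at most $\nu^x$ such sets. Fix a graph $H$ with these properties.

\begin{lemma}\label{le:few}
Any $s$ edges of $H$ form at most $21s(p^{3/2}\sqrt s+\log\nu)$ triangles.
\end{lemma}
\begin{proof}
Let $F$ be the graph formed by these edges and let $\delta\ge1$ be its degeneracy. Some subgraph of $F$, on $x$ vertices say, has minimum degree $\delta$. Then $x\le2s/\delta$, and (H3) gives $\delta\le6px+6\log\nu$. Together these yield $\delta\le\sqrt{12ps}+6\log\nu$.

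Order the vertices so that each $v$ has $o_v\le\delta$ later neighbors in $F$. Count each triangle at its first vertex, and apply (H3) to the later neighbors of that vertex. The number of triangles is at most
\[
\sum_v\bigl(3p\,o_v^2+3o_v\log\nu\bigr)\le3s(p\delta+\log\nu)\le21s(p^{3/2}\sqrt s+\log\nu).\qedhere
\]
\end{proof}

\begin{lemma}\label{le:random}
Let $G$ contain each edge of $H$ independently with probability $1/2$. Suppose that a supported algorithm with $t\ge1$ rounds and $B$-bit messages enumerates the triangles of $G$ with probability at least $2/3$. Then
\[
tB=\Omega\bigl(\min\{\nu^{1/3},\ \nu p^2/\log\nu\}\bigr).
\]
\end{lemma}
\begin{proof}
Fix the random bits so that the success probability over $G$ is at least $2/3$. The output of a vertex depends only on which of its edges are present and on the messages it receives. By (H1), each vertex therefore has at most $2^\kappa$ possible outputs, where $\kappa=O(\nu p\cdot tB)$. This remains true if the vertices are told a constant number of global parameters of $G$.

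Let $s=\kappa+\log(10\nu)$. A fixed list of triangles that uses more than $s$ edges is contained in $G$ with probability at most $2^{-s}$. So with probability at least $9/10$, no possible output of any vertex both uses more than $s$ edges and is contained in $G$.

Let $Y$ be the number of triangles of $H$. The number of triangles of $G$ has mean $Y/8$. Its variance is $O(Y\nu p)$, since a triangle shares an edge with at most $6\nu p$ others. By (H2) and Chebyshev's inequality, it is at least $Y/16$ with probability $1-o(1)$.

For some $G$, both events hold and the algorithm is correct. Each vertex then lists triangles formed by at most $s$ edges, so Lemma~\ref{le:few} gives
\[
(\nu p)^3/192\le21\,\nu s\,(p^{3/2}\sqrt s+\log\nu).
\]
Hence $s=\Omega(\min\{\nu^{4/3}p,\ \nu^2p^3/\log\nu\})$, while $s=O(\nu p\cdot tB)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lower}]
We may assume that $n$ and $\Delta$ are large. Let
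\[
\nu=\min\bigl\{n,\ \lfloor(\Delta^2/\log\Delta)^{3/4}\rfloor\bigr\},\qquad p=\tfrac14\,\nu^{-1/3}\sqrt{\log\nu}.
\]
Then $2\nu p+1\le\Delta$ and $\nu p^2/\log\nu=\nu^{1/3}/16$. Attach the other $n-\nu$ vertices as a path at one vertex of $H$, and let that vertex simulate the path. Lemma~\ref{le:random} with $B=O(\log n)$ gives $t=\Omega(\nu^{1/3}/\log n)$.
\end{proof}

Lemma~\ref{le:random} with $\nu=n$ gives $\Omega(n^{1/3}/\log n)$ for every $p\ge n^{-1/3}\sqrt{\log n}$. So in this range the bound holds even when all degrees are $\Theta(\Delta)$.

\subsection{Triangle Enumeration in Known Graphs}

\begin{theorem}\label{th:supported}
In the supported model, Enumeration can be solved deterministically in $O(1+\sqrt{\Delta\log\Delta}/\log n)$ rounds.
\end{theorem}

For $\Delta\le n^{2/3}$ this is within a factor $O(\log^{3/4}\Delta)$ of Theorem~\ref{th:lower}, up to the additive constant. For larger $\Delta$, the $\tilde O(n^{1/3})$ algorithm of~\cite{CS19} applies.

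\paragraph{Definitions.}
Let $F$ be a graph with at most $n$ vertices and maximum degree at most $\Delta$. Fix an integer $z\ge8\log\Delta+4$ and let $K=\lceil\sqrt{\Delta/z}\,\rceil$. An \emph{apex} of an edge is a common neighbor of its endpoints. A \emph{request} is a pair $(e,j)$ in which $j$ is an apex of $e$. It puts one unit of \emph{load} on each of the two edges between $j$ and $e$.

Given a coloring $\chi:V(F)\to[K]$, the request $(e,j)$ \emph{covers} every triangle $e\cup\{j'\}$ with $\chi(j')=\chi(j)$. A \emph{plan} is a coloring and a set of requests with the following properties.
\begin{description}
\item[(D1)] Every vertex has at most $6\Delta/K+z$ neighbors of each color.
\item[(D2)] Every triangle of $F$ is covered.
\item[(D3)] Every edge has load at most $400Kz$.
\end{description}
The bounds in (D1) and (D3) are both $O(\sqrt{\Delta z}+z)$.

\paragraph{Constructing a Plan.}
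Color the vertices independently and uniformly. Let $F_0=F$. For $s=0,1,\dots,\lfloor\log\Delta\rfloor$, let $\Lambda_s=\Delta/2^s$ and perform stage $s$ as follows.
\begin{enumerate}
\item Call an edge \emph{heavy} if it has more than $\Lambda_s/2$ apexes in $F_s$.
\item For every heavy edge $e$, and every color that occurs among its apexes in $F_s$, choose one such apex $j$ of that color uniformly and independently. Add the request $(e,j)$.
\item Delete the heavy edges from $F_s$ to obtain $F_{s+1}$.
\end{enumerate}

\begin{lemma}\label{le:plan}
Some outcome of this procedure is a plan. If $z\ge12\log n$, the outcome is a plan with probability at least $1-n^{-6}$.
\end{lemma}
\begin{proof}
The graphs $F_s$ do not depend on any random choice. By induction, every edge of $F_s$ has at most $\Lambda_s$ apexes in $F_s$. The last stage has $\Lambda_s<2$, so it destroys all remaining triangles. Every triangle is therefore contained in some $F_s$ in which one of its edges is heavy, and a request made in that stage covers it. So (D2) always holds.

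Call stage $s$ \emph{large} if $\Lambda_s\ge16Kz$. There are two kinds of bad events for the coloring.
\begin{itemize}
\item A given vertex has more than $6\Delta/K+z$ neighbors of a given color.
\item A given heavy edge of a large stage $s$ has fewer than $\Lambda_s/4K$ apexes of a given color in $F_s$.
\end{itemize}
In the second case the expected number of such apexes exceeds $\Lambda_s/2K\ge8z$. By the Chernoff bounds, each bad event has probability at most $2^{-z}$.

Fix a coloring that avoids the bad events, and fix an edge $e'$. In stage $s$ it lies in at most $\Lambda_s$ triangles of $F_s$, so at most $2\Lambda_s$ potential requests would load it. In a large stage each of them is made with probability at most $4K/\Lambda_s$. The stages that are not large have fewer than $64Kz$ such potential requests in total, by summing a geometric series. So the expected load of $e'$ is at most
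\[
8K(\log\Delta+1)+64Kz\le66Kz.
\]
An edge $e$ is heavy at most once, and it lies in at most one triangle together with $e'$. The load is therefore a sum of independent indicators. It exceeds $400Kz$ with probability at most $2^{-z}$.

There are at most $n^4$ events in all, so a union bound proves the second claim. For the first, use the Lov\'asz Local Lemma~\cite{AS16} twice. A coloring event involves at most $\Delta$ vertices, and a vertex is involved in at most $K\Delta^2\le\Delta^3$ events. A load event involves the choices of at most $2\Delta$ edges, and each edge affects at most $2\Delta$ loads. Each event thus depends on at most $\Delta^4$ others of its type, and $4\Delta^42^{-z}\le1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:supported}]
All vertices compute the same plan for the support $H$, with $z=\lceil8\log\Delta\rceil+4$. Each vertex $i$ sends two groups of bits to each neighbor $j$ in $H$.
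\begin{enumerate}
\item For every edge $\{i,j'\}$ of $H$ with $\chi(j')=\chi(j)$, it says whether that edge is in $G$.
\item For every request $(e,j)$ with $i\in e$, it says whether $e$ is in $G$.
\end{enumerate}
By (D1) and (D3), this is $O(\sqrt{\Delta\log\Delta})$ bits per edge.

Consider a triangle $e\cup\{j'\}$ covered by a request $(e,j)$. Both endpoints of $e$ are neighbors of $j$. So $j$ learns about $e$ from the second group, and about the other two edges from the first. It lists the triangle if all three are in $G$. By (D2), every triangle of $G$ is listed.
\end{proof}

\subsection{Triangle Enumeration and Counting in General Graphs}\label{se:general}

We return to plain \CONGEST. Recall that $\sigma=\sigma_f(n^3)$.

\begin{theorem}\label{th:general}
There is an explicit $f\in\NC$ for which the following problems can be solved in \CONGEST, w.h.p.
\begin{itemize}
\item[(a)] Routing on graphs of mixing time at most a given $\tau$, in $\poly(\sigma,\tau,\log n)$ rounds.
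\item[(b)] Detection and Counting, in $\poly(\sigma,\log n)$ rounds.
\item[(c)] Enumeration, in $\sqrt\Delta\cdot\poly(\sigma,\log n)$ rounds.
\end{itemize}
\end{theorem}

We use the following decomposition.

\begin{theorem}[Chang and Saranurak~\cite{CS20}]\label{th:decomp}
For every constant $\epsilon>0$, a randomized \CONGEST algorithm finds in $\polylog(n)$ rounds, w.h.p., a partition $E=E_m\cup E_r$ such that $|E_r|\le\epsilon|E|$ and every component induced by $E_m$ has conductance at least $1/\polylog(n)$.
\end{theorem}

We call these components \emph{clusters}. They have mixing time $\polylog(n)$~\cite{JS89}.

\begin{proof}[Proof of Theorem~\ref{th:general}]
Part (a) is Theorem~\ref{th:routing}(b) combined with Lemma~\ref{le:paths}.

For (b) and (c), apply Theorem~\ref{th:decomp} with $\epsilon=1/6$. As in~\cite{CPZ19}, a vertex of a cluster is \emph{good} if it has at least as many edges in $E_m$ as in $E_r$. An edge is \emph{settled} if it lies in $E_m$ and both endpoints are good. At most $2|E_r|$ edges of $E_m$ have an endpoint that is not good, so at most $|E|/2$ edges are unsettled. We handle the triangles that contain a settled edge, and then repeat on the graph of unsettled edges. There are $O(\log n)$ iterations.

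Fix a cluster, and let $F$ consist of all current edges incident to its good vertices. A triangle containing a settled edge of this cluster lies in $F$. It contains no settled edge of another cluster, because clusters are vertex-disjoint.

Run the preprocessing of Theorem~\ref{th:routing} in every cluster, with the circuits of Lemma~\ref{le:paths}. Each good vertex $i$ creates a record $(i,j)$ for each of its edges $\{i,j\}\in F$. It has at most twice as many records as slots, so we place two records in every slot, padding with blank ones. If the records have $b\le n^{1/2+o(1)}$ bits each, then by Theorem~\ref{th:routing}(a) the cluster can evaluate $f$ on them in $b\cdot\poly(\sigma,\log n)$ rounds.

\paragraph{Counting.}
A record holds the two identifiers and a bit that marks the edge as settled. The task \Count returns, in the first record, the number of triangles of $F$ that contain a marked edge. This task is in \NC. The owner of the first slot adds the result to its tally. Every triangle of $G$ is counted exactly once, in the first iteration in which one of its edges is settled. This proves (b).

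\paragraph{Enumeration.}
Let $z=\lceil12\log n\rceil$ and $K=\lceil\sqrt{\Delta/z}\,\rceil$. At the start of the algorithm, every vertex picks a uniform color from $[K]$ and announces it. Then each vertex $i$ sends to each neighbor $j$ the list of all neighbors of $i$ that have $j$'s color. W.h.p.\ this takes $O(\sqrt{\Delta z}+z)$ rounds.

The record $(i,j)$ now holds the two identifiers, their colors, $K$ random integers of $\lceil12\log n\rceil$ bits, and room for $400Kz$ identifiers. Its length is between $\sqrt\Delta$ and $\sqrt\Delta\polylog(n)$. The task \Requests runs the procedure of Lemma~\ref{le:plan} on $F$ with the given colors. To choose an apex of color $c$ for an edge, it reduces the $c$th random integer in the first record of that edge modulo the number of candidates. Over the whole algorithm, this changes the distribution of the choices by at most $n^{-6}$ in total variation distance. The output record $(i,j)$ lists all $i'$ such that $(\{i,i'\},j)$ is a request, truncated if there is no room.

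The procedure has $O(\log\Delta)$ stages, which is logarithmic in the input length. Each stage only counts, compares, and divides integers. So \Requests is in \NC.

By Lemma~\ref{le:plan}, w.h.p.\ the outcome is a plan for $F$, and then (D3) ensures that no list is truncated. Each good vertex $i$ forwards the list in record $(i,j)$ to its neighbor $j$, in $O(Kz)$ rounds. Every edge of $F$ has a good endpoint, so every request $(\{i,i'\},j)$ reaches $j$. The vertex $j$ intersects the color lists it received from $i$ and $i'$, and outputs the triangle $\{i,i',j'\}$ for each $j'$ in the intersection. Every output is a triangle of $G$, and by (D2) all triangles of $F$ are listed. This proves (c).
\end{proof}

\begin{cor}\label{cor:barrier}
Suppose that one of the following holds in randomized \CONGEST.
\begin{itemize}
\item[(i)] Detection or Counting cannot be solved in $\polylog(n)$ rounds.
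\item[(ii)] Routing cannot be solved in $\poly(\tau,\log n)$ rounds.
\item[(iii)] The complexity of Enumeration is not $\tilde\Theta(\min\{\sqrt\Delta,n^{1/3}\})$.
\end{itemize}
Then the function $f\in\NC$ has no circuits of size $N\polylog(N)$ and depth $\polylog(N)$.
\end{cor}
\begin{proof}
If $f$ has such circuits, then $\sigma\le\polylog(n)$. Theorem~\ref{th:general} then contradicts (i) and (ii). Together with Theorem~\ref{th:lower} and the $\tilde O(n^{1/3})$ algorithm of~\cite{CS19}, it also contradicts (iii).
\end{proof}

\subsection{Sparse Matrix Multiplication}

In the \emph{low-bandwidth model}~\cite{GHKSS22} there are $n$ computers. In each round, each computer may send one message and receive one message. Computer $x$ holds row $x$ of two $n\times n$ matrices $A$ and $B$, over a semiring whose elements fit in a message. It must output the wanted entries in row $x$ of $AB$. An instance is \emph{$d$-sparse} if the possibly nonzero positions of $A$, those of $B$, and the wanted positions each number at most $d$ in every row and column. In the supported version these positions are known in advance.

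The trivial bound is $O(d^2)$ rounds. Gupta et al.~\cite{GKSSV25}, improving on~\cite{GHKSS22}, obtained $O(d^{1.867})$ for semirings and $O(d^{1.832})$ for fields.

\begin{theorem}\label{th:mm}
For $d\ge2$ and any semiring, $d$-sparse matrix multiplication can be solved in $O(d^{3/2}\sqrt{\log d})$ rounds in the supported low-bandwidth model.
\end{theorem}
\begin{proof}
Let $H$ be the tripartite graph on three copies of $[n]$ whose edges are the positions of $A$, the positions of $B$, and the wanted positions. Its maximum degree is at most $2d$. Its triangles are exactly the products that must be computed. Computer $x$ simulates the three copies of $x$.

First give each entry of $A$ and $B$ to both endpoints of its edge. Fix a plan for $H$, and assign every triangle to one request that covers it. Run the communication of Theorem~\ref{th:supported}, sending the value of an edge in place of its bit, and a placeholder if the edge is a wanted position.

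A vertex $j$ now knows both factors of every triangle assigned to a request $(e,j)$. It computes these products and adds them up by wanted position. Each such position reached $j$ as a placeholder from one of its endpoints, and $j$ returns the partial sum to that endpoint. Finally, the two endpoints of each wanted position combine what they received at the row endpoint.

Each edge of $H$ carries $O(\sqrt{d\log d})$ messages, so each computer sends and receives $O(d^{3/2}\sqrt{\log d})$ messages. The pattern is known in advance. By K\H{o}nig's theorem it can be scheduled in that many rounds.
\end{proof}

\section{Conclusion}\label{se:conclusion}

Up to polylogarithmic factors, $\min\{\sqrt\Delta,n^{1/3}\}$ is the complexity of Enumeration in the supported model, and it is the largest \CONGEST lower bound available without circuit lower bounds. For Detection, Counting, and routing, the corresponding limit is polylogarithmic. What remains open is mostly on the side of algorithms.

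\begin{problem}
Can Enumeration be solved in $\Delta^{1-\Omega(1)}\cdot n^{o(1)}$ rounds of \CONGEST for all $\Delta$, or even in $\tilde O(\sqrt\Delta)$ rounds?
\end{problem}

A positive answer must also speed up Detection on graphs of small degree that have almost no triangles, where a plan is of no help.

\begin{problem}
Do path circuits of quality $\polylog(n)$ exist?
\end{problem}

This question makes no reference to distributed computing. By Theorem~\ref{th:routing}, a positive answer would remove the factor $2^{O(\sqrt{\log n})}$ from distributed expander routing. A negative answer would, by Lemma~\ref{le:paths}, be a superlinear circuit lower bound for a function in \NC.

\end{document}
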